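\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thm}{Theorem}

\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\bU}{\mathbf U}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\sing}{SS}

\begin{document}

\title{Long bilinear forms with hyper-Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

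\begin{abstract}
Let $K$ be a hyper-Kloosterman sum of rank $k\ge2$ modulo a prime $p$. We show that the P\'olya--Vinogradov bound for $\sum\alpha_m\beta_nK(cmn^{\pm1})$, with arbitrary coefficients, can be improved throughout the range $m,n\le p^{1-\eps}$. For the kernel $K(cm/n)$ we save a power of $p$, and the range is best possible for such a saving. For $K(cmn)$ with $k\ge3$ we save a factor $\exp(c_\eps\log p/\log\log p)$. The classical sum $\Kl_2(cmn)$ had been treated in this range by Shkredov, using growth in $\mathrm{SL}_2(\F_p)$. As an application, we evaluate the first moment of the character twists of an $L$-function of degree two against any Dirichlet polynomial of length $p^{1-\eps}$. The proof combines a trace method with the singular support of $\ell$-adic sheaves.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, put $\psi(x)=e^{2\pi ix/p}$, and let $\chi_1,\dots,\chi_k$ be characters of $\F_p^*$. For $x\in\F_p^*$ set
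\begin{equation}\label{defK}
K(x)=p^{-(k-1)/2}\sum_{x_1\cdots x_k=x}\chi_1(x_1)\cdots\chi_k(x_k)\,\psi(x_1+\dots+x_k).
\end{equation}
When the characters are trivial, this is the hyper-Kloosterman sum $\Kl_k(x)$. Given $c\in\F_p^*$ and $\sigma=\pm1$, we study the bilinear form
\[
B_c^\sigma(\alpha,\beta)=\sum_{1\le m\le M}\sum_{1\le n\le N}\alpha_m\beta_nK(cmn^\sigma),\qquad M,N<p.
\]
The Mellin transform of $K$ is a normalized product of Gauss sums. This gives the P\'olya--Vinogradov bound
\begin{equation}\label{PV}
|B_c^\sigma(\alpha,\beta)|\le p^{1/2}\|\alpha\|\|\beta\|.
\end{equation}
The problem is to decide for which lengths \eqref{PV} can be improved.

We use the following notation. The symbol $\|\cdot\|$ is the $\ell^2$ norm of a vector or the operator norm of a matrix, and $\|A\|_{2r}=(\tr(AA^*)^r)^{1/2r}$ is a Schatten norm. We write $d(n)$ for the divisor function and $g(\chi)=p^{-1/2}\sum_{x\ne0}\chi(x)\psi(x)$ for the normalized Gauss sum. Unless we say otherwise, implied constants do not depend on $p$, $c$, the characters $\chi_j$ or the coefficients.

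\begin{theorem}\label{main}
Let $0<\eps<1$ and $M,N\le p^{1-\eps}$. For all $c\in\F_p^*$ and all complex sequences $\alpha,\beta$, the following hold.
\begin{enumerate}
\item If $k\ge2$, then
\[
\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_nK(cmn^{-1})\ll_{k,\eps}p^{1/2-\eps^2/65}\|\alpha\|\|\beta\|.
\]
\item If $k\ge3$, then
\[
\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_nK(cmn)\ll_{k,\eps}p^{1/2}\exp\Big(-\frac{\eps^4\log p}{10^6\log\log p}\Big)\|\alpha\|\|\beta\|.
\]
\end{enumerate}
\end{theorem}

Fouvry, Kowalski and Michel \cite{FKM} proved bounds of P\'olya--Vinogradov strength for general trace functions. Kowalski, Michel and Sawin \cite{KMS,KMS2} went beyond them for hyper-Kloosterman sums when $M$ and $N$ are near $p^{1/2}$. The four authors together \cite{FKMS} extended this to a large class of trace functions and to monomial kernels, including $K(cm/n)$. These results are designed for short sums. For example, when $M=N$, Theorem 1.1 of \cite{KMS} improves on \eqref{PV} only for $N<p^{21/40}$.

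More is known for $\Kl_2(cmn)$, which is essentially the matrix of a group element in a representation of $\mathrm{GL}_2(\F_p)$. Shkredov \cite{Shk} used growth in $\mathrm{SL}_2(\F_p)$ to save a power of $p$ for this kernel on intervals of length $p^{1-\eps}$. See Blomer and Pascadi \cite{BP} for recent bounds to general moduli. For the kernels in Theorem \ref{main} no such group is available, and we know of no earlier improvement of \eqref{PV} when $\eps$ is small.

On the Mellin side, Theorem \ref{main} gives a weighted form of the equidistribution of Gauss sums, which in the unweighted case is due to Deligne and Katz \cite[Chapter 9]{Katz}.

\begin{corollary}\label{gauss}
Let $A(\chi)=\sum_{m\le p^{1-\eps}}\alpha_m\chi(m)$, where $\|\alpha\|=1$ and $\alpha$ may depend on $p$. Then for every continuous function $\phi$ on the unit circle,
\[
\frac1{p-1}\sum_{\chi\ne\chi_0}|A(\chi)|^2\phi\big(g(\chi)^2\big)\longrightarrow\int_0^1\phi(e^{2\pi it})\,dt\qquad(p\to\infty).
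\]
\end{corollary}

To see this, note that the weights $|A(\chi)|^2/(p-1)$ have total mass $1$, of which the principal character $\chi_0$ carries $O(p^{-\eps})$. By orthogonality,
\begin{equation}\label{mellin}
\frac1{p-1}\sum_\chi g(\chi)^k\overline{\chi}(x)=p^{-1/2}\Kl_k(x).
\end{equation}
So part (1) of Theorem \ref{main}, with $k=2,4,\dots$, verifies Weyl's criterion.

Our second application is to a problem in which \eqref{PV} gives an error term just as large as the main term.

\begin{theorem}\label{moment}
Let $L(\chi)$ denote either $L(\frac12,\chi)^2$, or $L(\frac12,f\otimes\chi)$ for a fixed holomorphic Hecke cusp form $f$ of level one. Let $0<\eps<1$ and $\kappa=\pm1$, and suppose that $|b_m|\le d(m)$. Then
\[
\frac2{p-1}\sum_{\substack{\chi\ne\chi_0\\ \chi(-1)=\kappa}}L(\chi)\sum_{m\le p^{1-\eps}}\frac{b_m\chi(m)}{\sqrt m}=b_1+O_{f,\eps}\big(p^{-\eps^2/600}\big).
\]
\end{theorem}

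The twist by a single value $\chi(m)$ is studied in \cite[Chapter 4]{BFKMMS}. For $L(\frac12,\chi)^2$, the average has the shape of the cross term in the second moment with the two-piece mollifier of Michel and VanderKam \cite{MV}. For the special coefficients arising there, Khan, Mili\'cevi\'c and Ngo \cite{KMN} reached total length $p^{5/8-\eps}$.

Theorem \ref{main} rests on an estimate for complete sums. Let $U$ be the operator on $\ell^2(\F_p^*)$ with matrix $U(x,y)=p^{-1/2}K(xy^\sigma)$, and let $E_h$ be multiplication by $\psi(hx)$. For $\mathbf h\in\F_p^{2r}$ put
\begin{equation}\label{defT}
W_{\mathbf h}=E_{h_1}UE_{h_2}U^*\cdots E_{h_{2r-1}}UE_{h_{2r}}U^*,\qquad T(\mathbf h)=\tr W_{\mathbf h}.
\end{equation}
Since $\|U\|\le1$, we always have $|T(\mathbf h)|\le p$.

\begin{theorem}\label{trace}
Suppose that $\sigma=-1$ and $k\ge2$, or that $\sigma=1$ and $k\ge3$. Let $s\ge2$, $r=4s$ and $p>k+2s$. There is a closed subvariety $Z\subset\mathbb A^{2r}$ of codimension at least $s-1$, whose components have total degree $O_{k,s}(1)$, such that
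\[
T(\mathbf h)\ll_{k,s}1\qquad\text{for all }\mathbf h\in\F_p^{2r}\setminus Z.
\]
\end{theorem}

The point is that the codimension can be made arbitrarily large, so that we can average over $\mathbf h$ in a very small box.

\begin{remark}
The mean square of $K$ on $\F_p^*$ is $1+O_k(1/p)$. Hence for large $p$ there is a $c$ with $\sum_{m\le M}|K(cm)|^2\ge M/2$, and the norm of $B_c^\sigma$ is then at least $(M/2)^{1/2}$. So no uniform power saving over \eqref{PV} is possible when $M=p^{1-o(1)}$, and the range in part (1) of Theorem \ref{main} is optimal. We make no such claim for the exponent $\eps^2/65$.
\end{remark}

\begin{remark}
The saving in part (2) exceeds every power of $\log p$, but it is not a power of $p$. Our argument is limited there by the maximal order of the divisor function. In both parts we use that the intervals start at the origin, which is not needed in \cite{Shk}.
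\end{remark}

Section \ref{sec:main} deduces Theorem \ref{main} from Theorem \ref{trace}, and Section \ref{sec:moment} contains the proof of Theorem \ref{moment}. Theorem \ref{trace} is proved in Section \ref{sec:trace}, the only section that uses $\ell$-adic sheaves.

\section{Proof of Theorem \ref{main}}\label{sec:main}

We play an upper bound for a trace against a lower bound for a multiplicity, as Sarnak and Xue \cite{SX} and Bourgain and Gamburd \cite{BG} did. Their multiplicities come from representation theory, while ours come from dilating the coefficients. We may assume that $p$ is large in terms of $k$ and $\eps$, and implied constants in this section depend on these two parameters. Put
\[
X=p^{1-\eps/2},\qquad s=\lceil2/\eps\rceil+1,\qquad r=4s\le16/\eps .
\]

The first step is an iterated $TT^*$ argument. As in \cite{KMS} and \cite[Lemma 2.2]{DLS}, we use square-root cancellation outside an exceptional set and the trivial bound on it.

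\begin{proposition}\label{schatten}
For $c\in\F_p^*$, the matrix $\mathcal M_c=\big(p^{-1/2}K(cmn^\sigma)\big)_{1\le m,n\le X}$ satisfies $\|\mathcal M_c\|_{2r}\ll1$.
\end{proposition}

\begin{proof}
Let $H=\lceil p^{\eps/2}/6\rceil$ and
\[
w(x)=\Big|\frac1H\sum_{0\le t<H}\psi(tx)\Big|^2=\sum_{|h|<H}a_h\psi(hx).
\]
Then $0\le a_h\le1/H$ and $\sum a_h=1$. If $1\le x\le X$ and $0\le t<H$, then $0\le tx/p\le1/6$. Hence $w(x)\ge1/4$ for such $x$.

Let $w_1$ and $w_2$ denote multiplication by $w(c^{-1}x)$ and by $w(x)$. The matrix $\mathcal M_c$ is obtained from a submatrix of $w_1^{1/2}Uw_2^{1/2}$ by multiplying each row and each column by a positive number at most $2$. Therefore
\[
4^{-2r}\|\mathcal M_c\|_{2r}^{2r}\le\tr(w_1Uw_2U^*)^r
=\sum_{|h_i|<H}a_{h_1}\cdots a_{h_{2r}}\,T(c^{-1}h_1,h_2,\dots,c^{-1}h_{2r-1},h_{2r}).
\]
By Theorem \ref{trace}, the points outside $Z$ contribute $O(1)$. By the Schwartz--Zippel bound for varieties, a variety of dimension $j$ and bounded total degree has $O(H^j)$ points in a product of $2r$ sets of size at most $2H$. So the points of $Z$ contribute
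\[
\ll p\cdot H^{-2r}\cdot H^{2r-s+1}\ll p^{1-\eps(s-1)/2}\le1.\qedhere
\]
\end{proof}

\begin{lemma}\label{amplify}
Let $\alpha^{(1)},\dots,\alpha^{(R)}$ and $\beta^{(1)},\dots,\beta^{(R)}$ be two families of sequences supported in $[1,X]$, whose Gram matrices have norm $O(1)$. If $B^\sigma_c(\alpha^{(i)},\beta^{(i)})=B$ for every $i$, then $B\ll p^{1/2}R^{-\eps/32}$.
\end{lemma}

\begin{proof}
Let $P_1$ and $P_2$ be the matrices with columns $\alpha^{(i)}$ and $\beta^{(i)}$. They have norm $O(1)$, and each diagonal entry of $P_1^{\mathsf T}\mathcal M_cP_2$ equals $p^{-1/2}B$. The $\ell^{2r}$ norm of the diagonal of a matrix is at most its Schatten norm. Thus
\[
R^{1/2r}p^{-1/2}|B|\le\|P_1\|\,\|\mathcal M_c\|_{2r}\,\|P_2\|\ll1,
\]
and $1/2r\ge\eps/32$.
\end{proof}

Normalize $\|\alpha\|=\|\beta\|=1$. For a positive integer $d$, let $D_d$ be the isometry of $\ell^2(\mathbb N)$ given by $(D_d\alpha)_{dm}=\alpha_m$, with $D_d\alpha$ vanishing off the multiples of $d$. If $d\le p^{\eps/2}$, then $D_d\alpha$ and $D_d\beta$ are supported in $[1,X]$.

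We first prove part (1). For every such $d$,
\[
B_c^{-1}(D_d\alpha,D_d\beta)=B_c^{-1}(\alpha,\beta).
\]
Let $d$ run over the $R\gg p^{\eps/2}/\log p$ primes in $(\frac12p^{\eps/2},p^{\eps/2}]$. An integer in $[1,X]$ is divisible by $O(1)$ of them. By the Cauchy--Schwarz inequality, $\|\sum_dz_dD_d\alpha\|^2\ll\sum_d|z_d|^2$ for all complex $z_d$, and likewise for $\beta$. Lemma \ref{amplify} gives
\[
B_c^{-1}(\alpha,\beta)\ll p^{1/2-\eps^2/64}\log p,
\]
which proves part (1).

For part (2) we must dilate by complementary divisors of one integer. Let $y=\frac\eps4\log p$, let $p_1,\dots,p_\omega$ be the primes in $(y/2,y]$, and let $Q$ be their product. Then $Q\le4^y\le p^{\eps/2}$, and for $d\mid Q$,
\begin{equation}\label{complement}
B^{1}_{c/Q}(D_d\alpha,D_{Q/d}\beta)=B_c^1(\alpha,\beta).
\end{equation}
Write $v_i(m)$ for the exponent of $p_i$ in $m$. The prime number theorem gives $\omega\sim y/(2\log y)$. Hence, for large $p$,
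\begin{equation}\label{omega}
\omega\ge\frac{\eps\log p}{9\log\log p},\qquad
\sum_{i=1}^\omega v_i(m)\le\frac{\log p}{\log(y/2)}\le\frac{9\omega}\eps\quad(m\le p).
\end{equation}

\begin{lemma}\label{hardy}
Let $\gamma$ be a unit vector supported in $[1,p]$, and let $d,d'$ be independent uniformly random divisors of $Q$. Then
\[
\mathbb E\,|\langle D_d\gamma,D_{d'}\gamma\rangle|\le\rho:=\exp(-\eps^2\omega/1600).
\]
\end{lemma}

\begin{proof}
We may replace $\gamma$ by $|\gamma|$. The expectation is then $\|\prod_i\frac12(1+D_{p_i})\gamma\|^2$.

Let $S$ be the right shift on $\ell^2(\{0,1,2,\dots\})$. Hardy's inequality says that
\[
\|(1-S)f\|^2\ge\frac14\sum_v\frac{|f(v)|^2}{(v+1)^2}.
\]
By the parallelogram law,
\[
\Big\|\frac{1+S}2f\Big\|^2\le\sum_v\Big(1-\frac1{16(v+1)^2}\Big)|f(v)|^2 .
\]
This is an inequality between positive operators, so it passes to tensor products. The operator $D_{p_i}$ is the shift in the variable $v_i$, and therefore
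\[
\Big\|\prod_i\frac{1+D_{p_i}}2\,\gamma\Big\|^2\le\sum_m|\gamma_m|^2\exp\Big(-\sum_i\frac1{16(v_i(m)+1)^2}\Big).
\]
By \eqref{omega}, the mean of $v_i(m)+1$ over $i$ is at most $10/\eps$. The lemma follows from the convexity of $t^{-2}$.
\end{proof}

Choose $R=\lfloor\rho^{-1/2}\rfloor$ divisors $d_1,\dots,d_R$ of $Q$ independently and uniformly. By Lemma \ref{hardy}, the absolute values of the off-diagonal entries in the Gram matrices of $(D_{d_i}\alpha)$ and $(D_{Q/d_i}\beta)$ have expected sum at most $2R^2\rho\le2$. So for some choice both matrices have norm at most $3$. Now \eqref{complement} and Lemma \ref{amplify} give
\[
B_c^1(\alpha,\beta)\ll p^{1/2}\rho^{\eps/64}=p^{1/2}\exp(-\eps^3\omega/102400).
\]
Together with \eqref{omega}, this proves part (2).

\section{Proof of Theorem \ref{moment}}\label{sec:moment}

Let $\lambda(n)$ be $d(n)$ or the normalized Hecke eigenvalue of $f$, according to the case. Then $\lambda(n)$ is real and $|\lambda(n)|\le d(n)$. For $\chi\ne\chi_0$ of parity $\kappa$, the $L$-function has conductor $p^2$ and root number $\iota g(\chi)^2$, where $\iota=\pm1$ depends only on $f$ and $\kappa$. The approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} gives
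\begin{equation}\label{afe}
L(\chi)=\sum_n\frac{\lambda(n)\chi(n)}{\sqrt n}\Phi\Big(\frac n{p^{1+\eps/2}}\Big)
+\iota g(\chi)^2\sum_n\frac{\lambda(n)\overline\chi(n)}{\sqrt n}\Phi\Big(\frac n{p^{1-\eps/2}}\Big).
\end{equation}
Here $\Phi$ depends only on $f$ and $\kappa$, and satisfies $\Phi(t)=1+O(t^{1/6})$ and $\Phi(t)\ll_A(1+t)^{-A}$.

Insert \eqref{afe} into the average. We may include $\chi_0$ in the resulting sum, at a cost of
\[
\ll p^{-1+o(1)}\big(p^{1+\eps/2}\,p^{1-\eps}\big)^{1/2}=p^{-\eps/4+o(1)}.
\]
We then detect the parity by the factor $\frac12(1+\kappa\chi(-1))$ and sum over all characters.

In the first sum of \eqref{afe}, only the terms with $mn\equiv\pm1\pmod p$ survive. The term $m=n=1$ gives $b_1+O(p^{-1/6})$. The others have $mn=jp\pm1$ with $j\ge1$. By the divisor bound and the decay of $\Phi$, they contribute
\[
\ll p^{o(1)}\sum_{j\le p^{1-\eps/2+o(1)}}(jp)^{-1/2}\ll p^{-\eps/4+o(1)}.
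\]

The second sum can be cut off at $n\le p^{1-\eps/3}$ with a negligible error. By \eqref{mellin}, it then contributes
\[
\frac\iota{\sqrt p}\sum_{n\le p^{1-\eps/3}}\sum_{m\le p^{1-\eps}}\frac{\lambda(n)}{\sqrt n}\Phi\Big(\frac n{p^{1-\eps/2}}\Big)\frac{b_m}{\sqrt m}\big(\Kl_2(nm^{-1})+\kappa\Kl_2(-nm^{-1})\big).
\]
Both coefficient sequences have norm $(\log p)^{O(1)}$. Part (1) of Theorem \ref{main}, with $\eps/3$ in place of $\eps$, bounds this by $p^{-\eps^2/585}(\log p)^{O(1)}$. The theorem follows.

\section{Proof of Theorem \ref{trace}}\label{sec:trace}

We use Xu's idea \cite{Xu}, developed in \cite{FKMS}, that moment bounds over extension fields imply a stratification. For $q=p^\nu$, compose $\psi$ with the trace and the $\chi_j$ with the norm, and replace $p$ by $q$ in \eqref{defK} and in the definition of $U$. Then \eqref{defT} defines $T$ on $\F_q^{2r}$. Most of the section is devoted to the following bound, in which the constant is allowed to depend on $p$.

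\begin{proposition}\label{moments}
Under the hypotheses of Theorem \ref{trace},
\[
\sum_{\mathbf h\in\F_q^{2r}}|T(\mathbf h)|^{2s}=O(q^{2r+1}),
\]
with a constant independent of $\nu$.
\end{proposition}

\subsection*{Reduction to an operator on a torus}
Put $n=2s$. Let $\eta_a=1$ for $1\le a\le s$ and $\eta_a=-1$ for $s<a\le n$, and set
\[
A(x)=\sum_{a=1}^n\eta_ax_a.
\]
On $\ell^2((\F_q^*)^n)$, let $\bU=U^{\otimes s}\otimes\overline U^{\otimes s}$, and let $\Pi$ be multiplication by the indicator function of $\{A=0\}$. The average of $E_h^{\otimes s}\otimes\overline E_h^{\otimes s}$ over $h\in\F_q$ is $\Pi$. Hence the average of $W_{\mathbf h}^{\otimes s}\otimes\overline W_{\mathbf h}^{\otimes s}$ is $(\Pi\bU\Pi\bU^*)^r$.

Let $\T=\Gm^n/\Gm\subset\mathbb P^{n-1}$, with quotient map $\pi:\Gm^n\to\T$. We view $\ell^2(\T(\F_q))$ as the space of functions invariant under scalars. It is preserved by $\Pi$, $\bU$ and $\bU^*$, and the projection onto it is the average of $D_t^{\otimes n}$, where $D_t$ is dilation by $t\in\F_q^*$. Therefore
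\begin{equation}\label{reduction}
q^{-2r}\sum_{\mathbf h}|T(\mathbf h)|^{2s}\le q^{-2r}\sum_{t\in\F_q^*}\sum_{\mathbf h}|\tr(D_tW_{\mathbf h})|^{2s}=(q-1)\,\|\Pi\bU\Pi\|_{2r}^{2r}.
\end{equation}
Here and below, Schatten norms are taken on $\ell^2(\T(\F_q))$. We must show that $\|\Pi\bU\Pi\|_{2r}=O(1)$.

Let $V\subset\T$ be the hyperplane $A=0$. Put $e=2k$ if $\sigma=-1$, and $e=2(k-2)$ if $\sigma=1$. Define the closed set
\[
\Delta=\{x\in\T:\ \text{for every $a$ there is $b\ne a$ with }x_a^e=x_b^e\}.
\]
We will show that the part of $\Pi\bU\Pi$ away from $\Delta$ is small.

\subsection*{Poisson brackets}
Work over $\overline\F_p$, and write a covector on $\Gm^n$ as $\sum\xi_a\,dx_a/x_a$. The Poisson bracket on $T^*\Gm^n$ is
\[
\{F,G\}=\sum_ax_a\Big(\frac{\partial F}{\partial x_a}\frac{\partial G}{\partial\xi_a}-\frac{\partial F}{\partial\xi_a}\frac{\partial G}{\partial x_a}\Big).
\]
If $F$ vanishes on a smooth Lagrangian subvariety, then its Hamiltonian vector field is tangent to that subvariety. So the functions vanishing there are closed under the bracket. This holds in any characteristic.

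\begin{lemma}\label{bracket}
Let $\sigma,k,p$ be as in Theorem \ref{trace}. For arbitrary signs $\eta_a,\eta_a'$, put $A=\sum\eta_ax_a$, and let
\[
B=\sum\eta_a'x_a\xi_a^{-k}\quad\text{or}\quad B=\sum\eta_a'x_a\xi_a^{k}\qquad\text{if }\sigma=-1,
\]
and $B=\sum\eta_a'x_a^{-1}\xi_a^k$ if $\sigma=1$. Let $\Lambda$ be a smooth irreducible locally closed Lagrangian subvariety of $\{\xi_1\cdots\xi_n\ne0\}$ on which $A=B=0$. Then for every $a$ there is $b\ne a$ such that $x_a^e=x_b^e$ and $\xi_a^e=\xi_b^e$ on $\Lambda$.
\end{lemma}

\begin{proof}
We use the following consequence of the Vandermonde determinant, in the function field of $\Lambda$. If all $c_a$ are nonzero and $\sum_ac_at_a^j=0$ for $0\le j<n$, then each $t_a$ equals $t_b$ for some $b\ne a$. Put $u_a=\eta_ax_a/\xi_a$.

First let $\sigma=-1$. The substitution $x_a\mapsto x_a\xi_a^k$ is symplectic and preserves the conclusion. It reduces the second choice of $B$ to the first, with $A$ and $B$ interchanged. So let $B=F_0$, where
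\[
F_j=\sum_a\eta_a'x_a\xi_a^{-k}u_a^j.
\]
We have $\{A,F_j\}=-(k+j)F_{j+1}$. Since $p>k+n$, the functions $F_0,\dots,F_{n-1}$ vanish on $\Lambda$. Thus for each $a$ there is $b\ne a$ with $u_a=u_b$ on $\Lambda$. Now $\{B,u_a-u_b\}$ must also vanish on $\Lambda$, and
\[
\{B,u_a\}=(k-1)\eta_a\eta_a'u_a^2\xi_a^{-k}.
\]
As $k\ge2$, we obtain $\xi_a^k=\pm\xi_b^k$. With $u_a=u_b$, this gives the conclusion.

Next let $\sigma=1$. Then $\{A,B\}=kC$, where $C=\sum\eta_a\eta_a'\xi_a^{k-1}$, so $C$ vanishes on $\Lambda$. Put
\[
v_a=\eta_a\eta_a'\xi_a^{k-2},\qquad F_j=\sum_a\eta_ax_av_a^j .
\]
We have $F_0=A$ and $\{F_j,C\}=(k-1)F_{j+1}$, so all $F_j$ vanish on $\Lambda$. Thus for each $a$ there is $b\ne a$ with $v_a=v_b$ on $\Lambda$. Finally, $\{A,v_a\}=(k-2)u_av_a$. As $k\ge3$, we obtain $u_a=u_b$, and the conclusion follows again.
\end{proof}

\subsection*{Singular support}
Fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. We use standard facts on perverse sheaves \cite{BBD}, on weights \cite{De} and on the Fourier transform \cite{Lau}. Recall that $\cK\in\pD^{\le j}$ means that $\dim\operatorname{supp}\mathcal H^i(\cK)\le j-i$ for all $i$. For a locally closed set $Y$, let $\cK_Y$ be the restriction of $\cK$ to $Y$, extended by zero. This operation preserves $\pD^{\le j}$.

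We also need the following results of Beilinson \cite{Bei}, extended to $\ell$-adic coefficients by Barrett \cite{Bar}.

\begin{thm}[Beilinson, Barrett]
A constructible complex $\cK$ on a smooth connected variety $X$ has a singular support $\sing(\cK)\subset T^*X$. It is a closed conical set of pure dimension $\dim X$ lying over the support of $\cK$, with the following properties.
\begin{enumerate}
\item[(a)] It is local on $X$ and is unchanged by tensoring with a lisse sheaf of rank one. It lies in the zero section if $\cK$ has lisse cohomology sheaves.
\item[(b)] In a distinguished triangle, the singular support of each term lies in the union of the other two. The singular support of a perverse sheaf is the union of those of its simple constituents.
\item[(c)] If $f$ is smooth, each covector in $\sing(f^*\cK)$ is the pullback of a covector in $\sing(\cK)$. If $f$ is a proper map of smooth varieties, each covector in $\sing(Rf_*\cK)$ pulls back, at some point of the fibre, to a covector in $\sing(\cK)$.
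\end{enumerate}
\end{thm}

If $\cP$ is a simple perverse sheaf with support $Y$, then $\sing(\cP)$ contains the conormal bundle of the smooth locus of $Y$. Indeed, near a general point of $Y$, properties (a) and (c) place $\sing(\cP)$ inside this irreducible bundle, and the dimensions agree.

We identify covectors on $\T$ with the vectors $\xi$ satisfying $\sum\xi_a=0$.

\begin{lemma}\label{functor}
There are functors $\cU$ and $\cU'$ on constructible complexes on $\T$, defined over $\F_p$, which act on trace functions as $\bU$ and $\bU^*$. They are exact for the perverse $t$-structure, and they preserve the property of having weights $\le0$.

Suppose that $(x,\xi)$ lies in $\sing(\cU\cK)$ or in $\sing(\cU'\cK)$, and that all $\xi_a$ are nonzero. Then the support of $\cK$ contains the point $y\in\T$ with
\[
y_a=\begin{cases}
(\eta_a\xi_a)^{-k}x_a&\text{for $\cU$, if }\sigma=-1,\\
(\eta_a\xi_a)^{k}x_a&\text{for $\cU'$, if }\sigma=-1,\\
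(\eta_a\xi_a)^{k}x_a^{-1}&\text{for both, if }\sigma=1.
\end{cases}
\]
\end{lemma}

\begin{proof}
For a character $\chi$, put $\theta(x)=\chi(\prod x_a^{\eta_a})$. This is a character of $\T(\F_q)$, because $\sum\eta_a=0$. Let $\mathbf G_\chi$ be multiplicative convolution with $q^{-s}\theta(x)\psi(A(x))$ on $(\F_q^*)^n$, and let $\mathbf J$ be induced by $x\mapsto x^{-1}$. By \eqref{defK},
\begin{equation}\label{factor}
\bU=\mathbf G_{\chi_1}\cdots\mathbf G_{\chi_k}\mathbf J^{(1+\sigma)/2},\qquad \mathbf G_\chi^*=\mathbf J\mathbf G_{\overline\chi}\mathbf J.
\end{equation}
Inversion is an automorphism of $\T$, and it acts on covectors by $(y,\xi)\mapsto(y^{-1},-\xi)$. It remains to study one operator $\mathbf G_\chi$.

Let $\cL_\theta$ and $\cL_{\psi(A)}$ be the Kummer and Artin--Schreier sheaves. On $\T$, the operator $\mathbf G_\chi$ corresponds to the convolution with compact supports
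\[
\cG\cK=\cK*_!R\pi_!\mathcal A,\qquad \mathcal A=\cL_\theta\otimes\cL_{\psi(A)}[n](s).
\]
Since $\mathcal A$ has weight $0$, the functor $\cG$ preserves weights $\le0$ by Deligne's theorem.

By base change, $\pi^*\cG\cK=\pi^*\cK*_!\mathcal A$. In the variables $z_a=\eta_a/y_a$, we have $A(x/y)=\sum x_az_a$. So, up to this change of variables and twists of rank one, convolution with $\mathcal A$ consists of extension by zero from $\Gm^n$ to $\mathbb A^n$, the Fourier transform, and restriction to $\Gm^n$. Each of these is $t$-exact, the first because the open immersion is affine. Since $\pi^*[1]$ is $t$-exact and conservative, $\cG$ is $t$-exact.

We claim that, when all $\xi_a$ are nonzero,
\begin{equation}\label{legendre}
(x,\xi)\in\sing(\cG\cK)\quad\Longrightarrow\quad(y,\xi)\in\sing(\cK),\qquad y_a=\frac{x_a}{\eta_a\xi_a}.
\end{equation}
Add the origin to each fibre of $\pi$. On the resulting line, the compactly supported cohomology of $\cL_{\psi(A)}$ vanishes unless the line lies in $A=0$. This gives a distinguished triangle
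\[
R\pi_!\cL_{\psi(A)}\longrightarrow(\overline{\mathbb Q}_\ell)_V(-1)[-2]\longrightarrow\overline{\mathbb Q}_\ell\longrightarrow
\]
on $\T$. Tensor it with $\cL_\theta$ and convolve with $\cK$. The third term becomes $\cL_\theta$ tensored with a constant complex. By (a) and (b), it can be ignored when $\xi\ne0$.

Up to a shift and a twist of rank one, the second term becomes the restriction to $\T$ of a Radon transform $R\mathrm{pr}_{2*}\mathrm{pr}_1^*\cK_1$. Here $\mathrm{pr}_1$ and $\mathrm{pr}_2$ are the smooth proper projections from
\[
I=\Big\{(z,x)\in\mathbb P^{n-1}\times\mathbb P^{n-1}:\sum z_ax_a=0\Big\},
\]
and $\cK_1$ is $\cK\otimes\cL_\theta^{-1}$, written in the variable $z$ and extended by zero to $\mathbb P^{n-1}$. By (c), there is a point $(z,\zeta)\in\sing(\cK_1)$ such that $(z,x)\in I$ and $(-\zeta,\xi)$ is conormal to $I$. Thus, for some scalar $t$,
\[
\xi_a=tz_ax_a,\qquad\zeta=-t\sum x_a\,dz_a .
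\]
All $\xi_a$ are nonzero, so $z$ lies in $\T$ and the extension by zero plays no role. With $y_a=\eta_a/z_a$, we have
\[
\zeta=-\sum\xi_a\frac{dz_a}{z_a}=\sum\xi_a\frac{dy_a}{y_a},\qquad y_a=\frac{tx_a}{\eta_a\xi_a}.
\]
This proves \eqref{legendre}. The lemma follows by composing the functors as in \eqref{factor}.
\end{proof}

\begin{lemma}\label{drop}
If $\cK\in\pD^{\le j}$ is supported on $V$, then $(\cU\cK)_{V\setminus\Delta}$ and $(\cU'\cK)_{V\setminus\Delta}$ belong to $\pD^{\le j-1}$.
\end{lemma}

\begin{proof}
We work over $\overline\F_p$. The perverse cohomology sheaves of $\cK$ are supported on $V$, so we may assume that $\cK$ is perverse and $j=0$. Let $\cP$ be a simple constituent of the perverse sheaf $\cU\cK$ or $\cU'\cK$, and let $Y$ be its support. It suffices to show that $\cP_{V\setminus\Delta}\in\pD^{\le-1}$.

Suppose that $Y\not\subset V$. Then $\dim(Y\cap V)<\dim Y$. Since $\cP$ is an intermediate extension, $\mathcal H^i(\cP)$ vanishes for $i<-\dim Y$ and has support of dimension less than $-i$ for $i>-\dim Y$. Hence $\cP_V\in\pD^{\le-1}$, which is enough.

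Suppose that $Y\subset V$. In the conormal bundle of the smooth locus of $\pi^{-1}(Y)$, let $\Lambda$ be the open set where all $\xi_a$ are nonzero. Over each point it contains the covector $dA$, whose coordinates are $\xi_a=\eta_ax_a$. So $\Lambda$ is a smooth irreducible Lagrangian that dominates $Y$.

The points of $\Lambda$ give points of $\sing(\cP)$, and hence of $\sing(\cU\cK)$ or $\sing(\cU'\cK)$. Since $\cK$ is supported on $V$, the point $y$ of Lemma \ref{functor} satisfies $A(y)=0$. This is an equation $B=0$ of the kind in Lemma \ref{bracket}. Also $A(x)=0$ on $\Lambda$, so that lemma gives $Y\subset\Delta$. Hence $\cP_{V\setminus\Delta}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
Write $\Pi=\Pi_0+\Pi_1$, where $\Pi_0$ and $\Pi_1$ are multiplication by the indicator functions of $V\cap\Delta$ and $V\setminus\Delta$. Then
\begin{equation}\label{split}
\Pi\bU\Pi=\Pi_1\bU\Pi+(\Pi_1\bU^*\Pi_0)^*+\Pi_0\bU\Pi_0 .
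\end{equation}

Consider the column of $(\Pi_1\bU\Pi\bU^*)^r$ indexed by $y\in\T(\F_q)$. It is the trace function of the complex obtained from the skyscraper sheaf at $y$ by applying
\[
\cK\longmapsto\big(\cU((\cU'\cK)_V)\big)_{V\setminus\Delta}
\]
$r$ times. By Lemmas \ref{functor} and \ref{drop}, this complex has weights $\le0$ and lies in $\pD^{\le-r}$. Its cohomology sheaves therefore lie in degrees $\le-r$, and all Frobenius eigenvalues on their stalks have modulus at most $q^{-r/2}$.

By proper base change, these complexes are the fibres of one constructible complex on $\T\times\T$ over $\F_p$. So the dimensions of their stalks are bounded independently of $y$ and $\nu$. Every matrix entry is thus $O(q^{-r/2})$. Since $r=2n$,
\[
\|\Pi_1\bU\Pi\|_{2r}^{2r}=\tr(\Pi_1\bU\Pi\bU^*)^r=O(q^{n-1-r/2})=O(1).
\]
Interchanging $\cU$ and $\cU'$, we get $\|\Pi_1\bU^*\Pi_0\|_{2r}\le\|\Pi_1\bU^*\Pi\|_{2r}=O(1)$.

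For the last term of \eqref{split}, we use the Hilbert--Schmidt norm on the whole of $\ell^2((\F_q^*)^n)$. At a point of $\pi^{-1}(\Delta)$, the numbers $x_a^e$ take at most $s$ distinct values. Hence $\pi^{-1}(\Delta)$ has $O(q^s)$ rational points. We have $|K|\le k$ by \cite[Theorem 4.1.1]{Katz}, so the entries of $\bU$ are $O(q^{-s})$. Thus $\Pi_0\bU\Pi_0$ has Hilbert--Schmidt norm $O(1)$.

All three terms of \eqref{split} have bounded Schatten norm $\|\cdot\|_{2r}$, and \eqref{reduction} completes the proof.
\end{proof}

\subsection*{From moments to a stratification}
The last step follows \cite{Xu} and \cite[Section 2]{FKMS}. We give the argument to make clear that the constant in Proposition \ref{moments} does not enter the result.

On expanding the trace, $T(\mathbf h)$ becomes $q^{-rk}$ times a sum over $(\F_q^*)^{2rk}$. The summand is a multiplicative character times $\psi$ of a fixed Laurent polynomial whose coefficients are affine functions of $\mathbf h$. So $T$ is the trace function of a complex $\mathcal T$ on $\mathbb A^{2r}$, which is mixed of integer weights by \cite{De}.

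By quantitative sheaf theory \cite[Theorems 6.8 and 6.23, Proposition 7.5]{QST}, the complexity of $\mathcal T$ is $O_{k,s}(1)$, and $\mathbb A^{2r}$ can be partitioned into $O_{k,s}(1)$ smooth connected locally closed subvarieties $Y$ over $\F_p$ with the following properties. Their closures have degree $O_{k,s}(1)$, and on each of them the sheaves $\mathcal H^i(\mathcal T)$ are lisse of total rank $O_{k,s}(1)$.

On one such $Y$, write
\[
\sum_i(-1)^i[\mathcal H^i(\mathcal T)]=\sum_jm_j[\mathcal F_j]
\]
in the Grothendieck group of lisse sheaves. Here the $\mathcal F_j$ are distinct and arithmetically irreducible, hence pure, and the $m_j$ are nonzero integers. If every $\mathcal F_j$ has weight $\le0$, then $T\ll_{k,s}1$ on $Y(\F_p)$.

Otherwise let $w\ge1$ be the largest weight, and let $T_w$ be the part of $T$ of weight $w$. By the trace formula and Deligne's theorem,
\[
q^{-\dim Y-w}\sum_{\mathbf h\in Y(\F_q)}|T_w(\mathbf h)|^2
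\]
is, up to $o(1)$, a finite linear combination of $\nu$-th powers of numbers of modulus one. These numbers come from the top compactly supported cohomology of the sheaves $\mathcal F_i\otimes\mathcal F_j^\vee$. By Schur's lemma, the coefficient of $1^\nu$ is $\sum m_j^2\ge1$, the sum being over the $\mathcal F_j$ of weight $w$. So the displayed quantity has Ces\`aro mean at least $1$ as $\nu\to\infty$.

On $Y(\F_q)$ we have $T=T_w+O(q^{(w-1)/2})$. By H\"older's inequality, it follows that
\[
\limsup_{\nu\to\infty}\ q^{-\dim Y-sw}\sum_{\mathbf h\in Y(\F_q)}|T(\mathbf h)|^{2s}>0 .
\]
Proposition \ref{moments} now forces $\dim Y\le2r+1-s$. Taking $Z$ to be the union of the closures of these $Y$ proves Theorem \ref{trace}.

\begin{thebibliography}{99}

\bibitem{Bar} O.~Barrett, \emph{The singular support of an $\ell$-adic sheaf}, arXiv:2309.02587.

\bibitem{Bei} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016), 1797--1819.

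\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BFKMMS} V.~Blomer, \'E.~Fouvry, E.~Kowalski, Ph.~Michel, D.~Mili\'cevi\'c, W.~Sawin, \emph{The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc. 282 (2023); arXiv:1804.01450.

\bibitem{BP} V.~Blomer, A.~Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.

\bibitem{BG} J.~Bourgain, A.~Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem{De} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{DLS} D.~Dong, X.~Li, W.~Sawin, \emph{Improved estimates for polynomial Roth type theorems in finite fields}, J. Anal. Math. 141 (2020), 689--705.

\bibitem{FKM} \'E.~Fouvry, E.~Kowalski, Ph.~Michel, \emph{Algebraic trace functions over the primes}, Duke Math. J. 163 (2014), 1683--1736.

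\bibitem{FKMS} \'E.~Fouvry, E.~Kowalski, Ph.~Michel, W.~Sawin, \emph{Bilinear forms with trace functions}, arXiv:2511.09459.

\bibitem{IK} H.~Iwaniec, E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Katz} N.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. 116, Princeton Univ. Press, 1988.

\bibitem{KMN} R.~Khan, D.~Mili\'cevi\'c, H.~T.~Ngo, \emph{Nonvanishing of Dirichlet $L$-functions, II}, Math. Z. 300 (2022), 1603--1613.

\bibitem{KMS} E.~Kowalski, Ph.~Michel, W.~Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. 186 (2017), 413--500.

\bibitem{KMS2} E.~Kowalski, Ph.~Michel, W.~Sawin, \emph{Stratification and averaging for exponential sums: bilinear forms with generalized Kloosterman sums}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020), 1453--1530.

\bibitem{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987), 131--210.

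\bibitem{MV} Ph.~Michel, J.~VanderKam, \emph{Non-vanishing of high derivatives of Dirichlet $L$-functions at the central point}, J. Number Theory 81 (2000), 130--148.

\bibitem{SX} P.~Sarnak, X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem{QST} W.~Sawin, A.~Forey, J.~Fres\'an, E.~Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023), 653--726.

\bibitem{Shk} I.~D.~Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory 220 (2021), 182--211.

\bibitem{Xu} J.~Xu, \emph{Stratification for multiplicative character sums}, Int. Math. Res. Not. 2020, no. 10, 2881--2917.

\end{thebibliography}

\end{document}
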